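\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Tiltings with infinitely many types and large deviations for the range of size-conditioned branching random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

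\begin{document}
\maketitle

\begin{abstract}
A random walk on $\Z^d$ indexed by a critical Bienaym\'e--Galton--Watson tree is a multitype tree with one type per site, and its range $R$ is the number of types that occur. We determine, with exact constants, how unlikely it is that such a tree with $n$ vertices uses few types. In every dimension, $\log\E[e^{-\nu R}]$ is equivalent to an explicit negative multiple of $n^{d/(d+4)}$. For $d\ge5$, we find the rate function of the event $\{R\le bn\}$, at speed $n^{1-4/d}$. These are the analogues for trees of the theorems of Donsker and Varadhan and of van den Berg, Bolthausen and den Hollander. Both rest on a large deviation principle for the type counts, obtained by tilting, whose rate function is the fourth-order functional $\int(\Delta f)^2/f$.
\end{abstract}

\tableofcontents

\section{Introduction}

In a multitype Bienaym\'e--Galton--Watson (BGW) tree, vertices reproduce independently, according to a law that depends on their type. A basic problem is to understand the tree when the vector $\bN$ counting the vertices of each type takes an atypical value. For finitely many types, this is done by exponential tilting, as for one type \cite{Jan12}; see P\'enisson \cite{Pen16}. Poudevigne and Th\'evenin \cite{PT25} described the geometry behind the method. For entire offspring distributions satisfying natural nondegeneracy conditions, every strongly accessible direction $X$ of $\bN$ corresponds to one critical tilting. It is found by maximizing a concave function $\theta\mapsto-X\cdot\chi(\theta)$. Local limits \cite{ADG18,PT25} and scaling limits \cite{ABST25} then follow from the critical case. The exponential cost of such conditionings was computed by Dembo, M\"orters and Sheffield \cite{DMS05}.

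These results keep the set of types finite and fixed. One of the most studied multitype trees has infinitely many: it is the critical branching random walk on $\Z^d$, where the type of a vertex is its position. The vector $\bN$ is then the field of local times, and the number $R$ of types present is the range. For a tree with $n$ vertices, the typical behaviour is known. The type counts live at scale $n^{1/4}$, where they converge to the integrated super-Brownian excursion \cite{Ald93,JM05}. By work of Le Gall and Lin \cite{LL15,LL16} and Zhu \cite{Zhu21}, $R$ is of order $n^{d/4}$ if $d\le3$, of order $n/\log n$ if $d=4$, and linear if $d\ge5$.

When the tree is replaced by a path, the atypical behaviour is classical as well. Donsker and Varadhan \cite{DV75,DV79} proved that $\log\E[e^{-\nu R}]\sim-cn^{d/(d+2)}$, where $c$ involves the Dirichlet eigenvalue of a ball. For the Wiener sausage in dimension $d\geq3$, van den Berg, Bolthausen and den Hollander \cite{BBH01} found the cost of reducing the volume by a constant factor; see \cite{Phe11} for the lattice. Both results rely on the large deviations of the occupation measure, whose rate function is $\int|\nabla f|^2/f$; see \cite{GKS07} for rescaled local times.

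Much less is known for trees. Dembo and Zeitouni \cite{DZ96} treated the opposite regime, in which the mass spreads unusually far. For $d\ge5$, Asselah, Schapira and Sousi \cite{ASS23} estimated the probability of large local times in terms of branching capacity, up to constants in the exponent. Bouttier, Di Francesco and Guitter \cite{BDG03} solved a one-dimensional model of trees between two walls exactly. In polymer physics, the entropy of a branched polymer with a given density was studied non-rigorously by Grosberg, Gutin and Shakhnovich \cite{GGS95}, and we claim no priority for the form of the functional below at that level. To our knowledge, sharp asymptotics for the lower deviations of the range have not been proved before.

The purpose of this paper is to carry the tilting method over to this infinite set of types, and to deduce the tree versions of the two classical theorems.

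\paragraph{Notation}
We write $B_\varrho$ for the open Euclidean ball of radius $\varrho$ centred at $0$, $|E|$ for the volume of a set $E$, and $\omega_d=|B_1|$. For an integer $\ell\ge1$, $\bT_\ell$ is the torus $\R^d/\ell\Z^d$. The heat semigroup on $\R^d$ or $\bT_\ell$ is $H_t=e^{t\Delta}$. Spaces of measures carry the weak topology, and we identify a measure with its density when it has one. The letters $c,C$ stand for positive constants that may change from line to line.

\paragraph{Outline of the paper}
Section \ref{sec:trees} contains the model and the known facts that we use, and Section \ref{sec:results} the statements. Section \ref{sec:E} studies the rate function. The large deviations of the type counts are proved in Section \ref{sec:ldp}. Section \ref{sec:range} relates the range to the type counts, and Section \ref{sec:proof} concludes.

\section{Background on random trees}\label{sec:trees}

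\subsection{Branching random walks as multitype trees}

Fix $d\ge1$ and a distribution $\mu$ on $\Z_+$ with mean $1$ and variance $\sigma^2>0$. We assume that
\[
\psi(t):=\log\sum_k\mu_ke^{tk}
\]
is finite for some $t>0$. Let $P$ be the transition operator of simple random walk on $\Z^d$. Under $\Prob$, $\cT$ is a plane BGW tree with offspring distribution $\mu$. Its root is placed at $0$, and every other vertex is placed at a uniform neighbour of the position of its parent, independently. We denote by $S_v$ the position, or type, of a vertex $v$, and by $\cT_v$ the subtree formed by $v$ and its descendants. Set
\[
N_x=\#\{v\in\cT:S_v=x\},\qquad R=\#\{x\in\Z^d:N_x>0\}.
\]
An integer $n$ is \emph{admissible} if $\Prob(\#\cT=n)>0$, and we then write $\Prob_n=\Prob(\,\cdot\mid\#\cT=n)$. Let $\mathsf d$ be the gcd of the support of $\mu$. Admissible integers are congruent to $1$ modulo $\mathsf d$, and the converse holds for large integers. All limits are taken along admissible sizes.

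\subsection{Classical estimates}

\begin{itemize}
\item[(F1)] List the offspring numbers $\xi_0,\xi_1,\dots$ in depth-first order, and set $W_k=\sum_{i<k}(\xi_i-1)$. Under $\Prob_n$, the $\xi_i$ are i.i.d.\ variables conditioned on $W$ first hitting $-1$ at time $n$. Without conditioning, $W$ first hits $-j$ at time $k$ with probability $\frac jk\Prob(W_k=-j)$. Uniformly in $j\equiv k$ modulo $\mathsf d$,
\[
\sqrt k\,\Prob(W_k=-j)=\frac{\mathsf d}{\sigma\sqrt{2\pi}}e^{-j^2/(2\sigma^2k)}+o(1).
\]
In particular $\Prob(\#\cT=n)\asymp n^{-3/2}$. See \cite{Jan12}.
\item[(F2)] Fix $h\ge1$. The sum over vertices $v$ at height $h$ of the law of $(\cT,v)$ is the following probability measure $\Prob^*$ \cite{LPP95}. A \emph{spine} $v_0,\dots,v_h=v$ starts from the root. Each $v_i$ with $i<h$ has $k$ children with probability $k\mu_k$, and a uniform one is $v_{i+1}$. The other children, whose mean number is $\sigma^2$, carry independent BGW trees called \emph{bushes}. The vertex $v_h$ carries one more independent BGW tree. Positions are assigned as before.
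\item[(F3)] Under $\Prob_k$, the variables $k^{-1/4}\max_v|S_v|$ are tight \cite{JM05}.
\item[(F4)] Under $\Prob_k$, the expected number of pairs of vertices at distance $j\ge1$ is at most $Cjk$ \cite{DJ11}.
\item[(F5)] If $d\ge5$, there is $c_*\in(0,1]$ such that $R/k\to c_*$ in probability under $\Prob_k$ \cite{LL16}.
\end{itemize}
We also use McDiarmid's inequality. If $Y$ is a function of independent variables, and changing the $i$-th one changes $Y$ by at most $c_i$, then $\Prob(|Y-\E Y|\ge u)\le2\exp(-2u^2/\sum c_i^2)$.

\section{Statement of the results}\label{sec:results}

\subsection{Exponential tiltings and the functional $\cE$}

Let $\theta:\Z^d\to\R$ be uniformly small. As in \cite{PT25}, the exponential tilting $\Prob^\theta$ is obtained by giving a weight $e^{\theta_y}$ to each child of type $y$ and renormalizing each offspring distribution. In our model, the function $\chi$ of \cite{PT25} is
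\[
\chi_x(\theta)=\psi\big(\log Pe^\theta(x)\big)-\theta_x .
\]
Multiplying the weights over the vertices of a finite tree $\bt$ with positions gives
\begin{equation}\label{eq:tilt}
\Prob^\theta(\bt)=\Prob(\bt)\exp\Big(-\theta_0-\sum_xN_x(\bt)\chi_x(\theta)\Big).
\end{equation}
The following functional is the continuum counterpart of $\sup_\theta(-X\cdot\chi(\theta))$.

\begin{Definition}
For a finite measure $\nu$ on $\R^d$ or $\bT_\ell$, set
\[
\cE(\nu)=\sup_{w\in C_c^\infty}\int(\Delta w-w^2)\,d\nu .
\]
\end{Definition}

When $\cE(\nu)$ is finite, $\nu$ has a density $f$ and $\cE(f)=\frac14\int(\Delta f)^2/f$ (Lemma \ref{lem:basic}).

Let $\varrho_d$ be the supremum of the radii $\varrho$ such that $\Delta w=w^2+1$ has a radial solution in $B_\varrho$. In other words, $\varrho_d$ is the supremum, over $w(0)\in\R$, of the blow-up time of
\[
w''+\frac{d-1}{r}\,w'=w^2+1,\qquad w'(0)=0 .
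\]
We will see that $0<\varrho_d<\infty$. Set
\[
\beta=\frac1{2d^2\sigma^2},\qquad\lambda_d=\varrho_d^4\,\omega_d^{4/d}.
\]

\subsection{Main results}

\begin{Theorem}\label{thm:small}
Let $d\ge1$. Assume that $r_n\to\infty$, $r_n=o(n)$ and $n\,r_n^{-4/d}/\log^2n\to\infty$. Then
\[
\log\Prob_n(R\le r_n)\sim-\beta\lambda_d\,\frac n{r_n^{4/d}} .
\]
\end{Theorem}

Declare each site to be a trap with probability $1-e^{-\nu}$, independently. The probability that the whole tree avoids the traps is then $\E_n[e^{-\nu R}]$.

\begin{Corollary}\label{cor:traps}
For all $d\ge1$ and $\nu>0$,
\[
\lim_{n\to\infty}\frac{\log\E_n[e^{-\nu R}]}{n^{d/(d+4)}}=-\frac{d+4}4\Big(\frac{4\beta\lambda_d}d\Big)^{d/(d+4)}\nu^{4/(d+4)} .
\]
\end{Corollary}

For $d\ge5$, the last assumption of Theorem \ref{thm:small} is automatic, and only the linear regime remains. With $c_*$ as in (F5), define
\[
\Psi(f)=\int\big(1-e^{-c_*f}\big),\qquad
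J(b)=\inf\big\{\cE(f):f\text{ a probability density on }\R^d,\ \Psi(f)\le b\big\}.
\]

\begin{Theorem}\label{thm:linear}
Let $d\ge5$ and $0<b<c_*$. Then $0<J(b)<\infty$, and
\[
\log\Prob_n(R\le bn)\sim-\beta J(b)\,n^{1-4/d}.
\]
\end{Theorem}

Both theorems rely on the large deviations of the type counts. We call \emph{scale} a sequence of integers $a=a_n$ such that
\begin{equation}\label{eq:scale}
a\to\infty\qquad\text{and}\qquad s:=n/a^4\quad\text{satisfies}\quad s/\log^2n\to\infty .
\end{equation}
Given a scale, let $L=\frac1n\sum_xN_x\delta_{x/a}$.

\begin{Theorem}\label{thm:ldp}
For every scale, every compact set $\mathcal K$ and every open set $\cO$ of probability measures on $\R^d$,
\[
\limsup\frac1s\log\Prob_n(L\in\mathcal K)\le-\beta\inf_{\mathcal K}\cE,\qquad
\liminf\frac1s\log\Prob_n(L\in\cO)\ge-\beta\inf_{\cO}\cE .
\]
Moreover, $\log\Prob_n(\max_v|S_v|\le a)\sim-\beta\varrho_d^4\,n/a^4$.
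\end{Theorem}

\begin{Remark}
For $d\le4$, Theorem \ref{thm:small} leaves out a polylogarithmic window below the typical value of $R$. We do not treat this window, nor offspring distributions without exponential moments.
\end{Remark}

\emph{Idea of the proof.}
The upper bound for $L$ comes from \eqref{eq:tilt}, with $\theta$ of order $a^{-2}$. For the lower bound, the critical tilting of \cite{PT25} is implicit, and the number of types diverges. We replace it by an explicit critical process with a prescribed asymptotic direction, in which only the mean numbers of children are changed. To pass from $L$ to $R$, we follow the general scheme of \cite{DV79,BBH01}: fold the walk onto a torus, then use concentration for conditionally independent pieces. Here the pieces are subtrees, which contain almost all the vertices even under a large deviation event. Finally, $\lambda_d$ is identified by a Faber--Krahn inequality for $\cE$. The link between critical branching and equations of the form $\Delta w=w^2$ is classical \cite{LG99}.

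\section{Properties of the functional $\cE$}\label{sec:E}

By definition, $\cE$ is lower semicontinuous, subadditive, positively homogeneous and translation invariant. Hence convolution with a probability measure does not increase it. On $\R^d$, we have $\cE(f(\cdot/u))=u^{d-4}\cE(f)$.

\subsection{Regularity and truncation}

\begin{Lemma}\label{lem:basic}
A probability measure has finite energy $\cE$ if and only if it has a density $f$ with $\Delta f=Af$, in the sense of distributions, for some $A\in L^2(f)$. In this case,
\begin{equation}\label{eq:heat}
\cE(f)=\frac14\int A^2f,\qquad\|f-H_tf\|_1\le2t\sqrt{\cE(f)} .
\end{equation}
On $\bT_\ell$, the probability densities with $\cE\le M$ form a compact subset of $L^1$.
\end{Lemma}

\begin{proof}
Optimizing over multiples of $w$ gives $|\int\Delta w\,d\nu|\le2\sqrt{\cE(\nu)}\,\|w\|_{L^2(\nu)}$. So if $\cE(\nu)<\infty$, then $\Delta\nu=A\nu$ with $A\in L^2(\nu)$. Conversely, if $\Delta\nu=A\nu$, then $\cE(\nu)=\sup_w\int(Aw-w^2)\,d\nu=\frac14\int A^2d\nu$. The measure $\Delta\nu$ has total variation at most $2\sqrt{\cE(\nu)}$, so $\|\nu-H_t\nu\|\le2t\sqrt{\cE(\nu)}$ in total variation. Letting $t\to0$ shows that $\nu$ has a density. Compactness follows from \eqref{eq:heat}, because $H_t$ is a compact operator on $L^1(\bT_\ell)$.
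\end{proof}

For large $\ell$, fix a smooth function $\zeta_\ell:\R^d\to[0,1]$ with compact support in the cube $(-\ell/2,\ell/2)^d$. We take it equal to $1$ at the points of the cube at distance at least $\sqrt\ell$ from the boundary, with $|\nabla\zeta_\ell|^2+|\nabla^2\zeta_\ell|\le C/\ell$.

\begin{Lemma}\label{lem:cut}
Let $f$ be a probability density on $\bT_\ell$, seen as a periodic function. The function $\zeta_\ell^4f$ on $\R^d$ satisfies
\[
\cE(\zeta_\ell^4f)^{1/2}\le\cE(f)^{1/2}+C\ell^{-1/2}(1+\cE(f))^{1/4}.
\]
After a suitable translation of $f$, we also have $\int\zeta_\ell^4f\ge1-C\ell^{-1/2}$.
\end{Lemma}

\begin{proof}
Replacing $f$ by $H_tf$ and using lower semicontinuity, we may assume that $f$ is smooth and positive. Put $u=\log f$, $A=\Delta f/f$ and $Q=|\nabla u|^2$, so that $\Delta u=A-Q$. Bochner's identity reads $\frac12\Delta Q=|\nabla^2u|^2+\nabla u\cdot\nabla(A-Q)$. Multiply it by $f$ and integrate by parts on the torus:
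\[
\int fA\Big(A-\frac Q2\Big)=\int f|\nabla^2u|^2\ge\frac1d\int f(A-Q)^2 .
\]
By Cauchy--Schwarz, $\|Q\|_{L^2(f)}\le C\|A\|_{L^2(f)}$. Thus $\int|\nabla f|^2/f=\int fQ\le C\sqrt{\cE(f)}$. On the other hand,
\[
\frac{|\Delta(\zeta_\ell^4f)|}{\zeta_\ell^2\sqrt f}\le\frac{|\Delta f|}{\sqrt f}+\frac C{\sqrt\ell}\frac{|\nabla f|}{\sqrt f}+\frac C\ell\sqrt f .
\]
Taking $L^2$ norms on the cube proves the first claim. The second follows by averaging over translations.
\end{proof}

\begin{Definition}
Let $\phi(y)=1-|y|^2/\varrho^2$. A probability density $g$ is \emph{regular of radius $\varrho$} if $g=g_0+c\,\phi_+^4$, where $c>0$ and $g_0\ge0$ is smooth with compact support in $B_\varrho$.
\end{Definition}

\begin{Corollary}\label{cor:dense}
Every probability density $f$ on $\R^d$ with finite energy is an $L^1$ limit of regular densities $g_j$ with $\limsup\cE(g_j)\le\cE(f)$. If $f$ is supported in a compact subset of $B_\varrho$, they can be taken of radius $\varrho$.
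\end{Corollary}

\begin{proof}
Let $f_\ell=\sum_{z\in\Z^d}f(\cdot+\ell z)$. By Lemma \ref{lem:basic} and Cauchy--Schwarz, its energy on $\bT_\ell$ is at most $\cE(f)$. Since $\zeta_\ell^4f_\ell\to f$ in $L^1$, Lemma \ref{lem:cut} reduces the problem to compactly supported $f$. We then mollify, add a small multiple of $\phi_+^4$, which has finite energy, and normalize.
\end{proof}

\subsection{Balls are optimal}

\begin{Proposition}\label{prop:FK}
\begin{itemize}
\item[(i)] We have $0<\varrho_d<\infty$, and the minimum of $\cE$ over probability measures on $\overline{B_\varrho}$ is $(\varrho_d/\varrho)^4$.
\item[(ii)] If $f$ is a probability density on $\R^d$ with $|\{f>0\}|\le1$, then $\cE(f)\ge\lambda_d$.
\end{itemize}
\end{Proposition}

\begin{proof}
(i) Call $\lambda(\varrho)$ this minimum. It is finite, and $\lambda(\varrho)=\varrho^{-4}\lambda(1)$ by scaling. The integral $\int(\Delta w-w^2)\,d\nu$ is concave in $w$. It is linear and continuous in $\nu$, which ranges over a compact convex set. The minimax theorem therefore gives
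\begin{equation}\label{eq:dual}
\lambda(\varrho)=\sup_w\min_{\overline{B_\varrho}}(\Delta w-w^2).
\end{equation}
By concavity, we may restrict to radial $w$. Taking $w=\eps|y|^2$ on the ball shows that $\lambda(\varrho)>0$.

If $\lambda(\varrho)>1$, the equation $\Delta w=w^2+1$ has a radial subsolution on $\overline{B_\varrho}$. Large constants are supersolutions, so monotone iteration produces a radial solution, and $\varrho\le\varrho_d$. Conversely, if $\varrho<\varrho_d$, then \eqref{eq:dual} gives $\lambda(\varrho)\ge1$. Hence $\lambda(1)=\varrho_d^4$.

(ii) We may assume $\cE(f)<\infty$. Let $B=B_\varrho$ have volume larger than $1$, and let $0<\lambda<\lambda(\varrho)$. Choose a smooth radial $w$ with $\Delta w-w^2\ge\lambda$ on $\overline B$. Being subharmonic, $w$ is nondecreasing in $|y|$ on $B$. Let $w_0$ be its boundary value, and set $u=(w_0-w)\mathbf 1_B$.

Let $f^*$ be the symmetric decreasing rearrangement of $f$. It is supported in a compact subset of $B$. Choose a set of volume $|B|$ containing $\{f>0\}$. By Ryff's theorem \cite{Ryf70}, $f$ is, on this set, the composition of its one-dimensional decreasing rearrangement with a measure-preserving map onto $[0,|B|]$. Composing the decreasing rearrangement of $u$ with the same map, we obtain a bounded function $U\geq0$ such that $(f,U)$ and $(f^*,u)$ are jointly equimeasurable.

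The Riesz rearrangement inequality \cite[Theorem 3.7]{LL01} gives $\int UH_tf\le\int uH_tf^*$. Since $\int Uf=\int uf^*$, we get
\[
\int U\,\frac{f-H_tf}t\ge\int f^*\,\frac{u-H_tu}t .
\]
Let $t\to0$. As $\Delta f\in L^1$, and $u$ is smooth near the support of $f^*$, this yields $-\int U\Delta f\ge\int f^*\Delta w$. Put $V=w_0-U$, and note that $\int\Delta f=0$. By \eqref{eq:heat},
\[
\cE(f)\ge\int(V\Delta f-V^2f)\ge\int f^*(\Delta w-w^2)\ge\lambda .
\]
Finally, let $\lambda\uparrow\lambda(\varrho)$ and $|B|\downarrow1$.
\end{proof}

\subsection{The function $J$}

The functional $\Psi$ is increasing, subadditive and $c_*$-Lipschitz on nonnegative functions in $L^1$. We call \emph{bump} a multiple of $\phi_+^4$. A bump of mass $m$ whose support has volume $v$ satisfies
\begin{equation}\label{eq:bump}
\cE=Cm\,v^{-4/d},\qquad\Psi\le v .
\end{equation}

\begin{Lemma}\label{lem:J}
For $d\ge5$, the function $J$ is finite and continuous on $(0,\infty)$, and positive on $(0,c_*)$.
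\end{Lemma}

\begin{proof}
Finiteness follows from \eqref{eq:bump}. Let $f$ be a probability density with $\Psi(f)\le b$, and let $0<\eps<1$. Add to $f(\cdot/(1-\eps)^{1/d})$ a bump of mass $\eps$ and volume $\eps b/2$. This shows that
\[
J((1-\eps/2)b)\le J(b)+Cb^{-4/d}\eps^{1-4/d}.
\]
Since $J$ is nonincreasing, it is continuous.

Next, $\|H_tf\|_\infty\le Ct^{-d/2}$, so \eqref{eq:heat} gives $\Psi(f)\ge c_*-Ct^{-d/2}-2c_*t\sqrt{\cE(f)}$. Taking $t$ large shows that $J(b)>0$ for $b<c_*$.
\end{proof}

\section{Large deviations of the type counts}\label{sec:ldp}

Throughout this section, a scale $a$ is fixed.

\subsection{The upper bound}

\begin{Proposition}\label{prop:upper}
The upper bound of Theorem \ref{thm:ldp} holds. It also holds for the projection of $L$ on $\bT_\ell$, for all closed sets of probability measures on $\bT_\ell$.
\end{Proposition}

\begin{proof}
Let $w$ be smooth, and either compactly supported or periodic. Set $\theta_x=-(d\sigma^2a^2)^{-1}w(x/a)$. Uniformly in $x$,
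\[
\log Pe^\theta(x)=\theta_x-\beta a^{-4}\Delta w(x/a)+O(a^{-5}).
\]
Since $\psi(t)=t+\sigma^2t^2/2+O(t^3)$, it follows that
\[
\chi_x(\theta)=-\beta a^{-4}(\Delta w-w^2)(x/a)+O(a^{-5}).
\]
Sum \eqref{eq:tilt} over the trees with $n$ vertices. By (F1) and \eqref{eq:scale},
\[
\E_n\exp\Big(\beta s\int(\Delta w-w^2)\,dL\Big)\le Cn^{3/2}e^{Cs/a}=e^{o(s)} .
\]
Markov's inequality and a finite covering give the bound for compact sets \cite[Theorem 4.5.3]{DZ98}. On the torus, closed sets of probability measures are compact.
\end{proof}

\subsection{A critical process with prescribed direction}

The rest of the section proves the following lower bound.

\begin{Proposition}\label{prop:lower}
Let $g$ be regular of radius $\varrho$, let $\cO$ be a neighbourhood of $g$, and let $\varrho'>\varrho$. Then
\[
\liminf\frac1s\log\Prob_n\big(L\in\cO,\ \max_v|S_v|\le\varrho'a\big)\ge-\beta\cE(g).
\]
\end{Proposition}

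On $\Z^d$, set
\[
G(x)=g(x/a),\qquad F=PG,\qquad D=\{G>0\}.
\]
Suppose that a vertex of type $x\in D$ has on average $G(x)/F(x)$ children, placed by simple random walk steps, and that other types have no children. Since $P$ is symmetric, the mean matrix has left eigenvector $F$ and right eigenvector $G$, both with eigenvalue $1$. This process is therefore critical, with asymptotic direction $F$. The associated Markov kernel on $D$ is
\[
K(x,y)=\frac{P(x,y)G(y)}{F(x)} .
\]
It is reversible with respect to $\pi=GF/Z$, where $Z=\sum_xG(x)F(x)\asymp a^d$.

\begin{Lemma}\label{lem:G}
For large $a$, the following holds.
\begin{itemize}
\item[(i)] $G\le(1+Ca^{-2})F$.
\item[(ii)] $(F-G)^2\le Ca^{-4}F$.
\item[(iii)] The second largest eigenvalue of $K$ is at most $1-ca^{-2}$.
\end{itemize}
\end{Lemma}

\begin{proof}
We write $\phi$ for $\phi(x/a)$. On $D$, we have $G\asymp\phi^4$ and $F\asymp(\phi+1/a)^4$. Taylor's formula gives $|F-G|\le Ca^{-2}(\phi+1/a)^2$ on $D$. Outside $D$, we have $F\le Ca^{-4}$. This proves (ii), and it proves (i) where $\phi$ is bounded away from $0$.

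Where $\phi>0$ is small, $g$ is locally a multiple of $\phi_+^4$, and we claim that $F\ge G$. By Jensen's inequality, it is enough to show that $P(\phi_+^2)\ge\phi^2$. The values of $\phi$ at the neighbours of $x$ are $u\pm t_i$, where $u=\phi-(\varrho a)^{-2}$ and $\sum_it_i^2=4(1-\phi)(\varrho a)^{-2}$. If $u<0$, the claim is clear, because one of these values is at least $c/a$. If $u\ge0$, we use $(u+t)_+^2+(u-t)_+^2\ge2u^2+t^2$ and obtain
\[
P(\phi_+^2)\ge\phi^2+\Big(\frac{2(1-\phi)}d-2\phi\Big)(\varrho a)^{-2}.
\]
This is at least $\phi^2$ when $\phi\le1/(d+1)$.

For (iii), we use canonical paths \cite{DS91}. The weight of an edge $e=zz'$ of $D$ is $\pi(z)K(z,z')=G(z)G(z')/(2dZ)$. It suffices to join each pair $x,y\in D$ by a path of length at most $Ca$ such that, for each edge $e$, the sum of $\pi(x)\pi(y)$ over the paths using $e$ is at most $Ca$ times the weight of $e$.

Let $x'$ be a neighbour of $x$ of minimal norm. Then $G(x')\asymp F(x)$, so the edge $xx'$ has weight comparable to $\pi(x)$. Our path goes from $x$ to $x'$, then to $y'$, then to $y$. Its first and last edges cause no difficulty. From $x'$ to $y'$, we adjust the coordinates one after the other, beginning with those for which $|y'_i|\le|x'_i|$. This part of the path stays in the ball of radius $\max(|x'|,|y'|)$. Its edges thus have weight at least $c\min(\pi(x),\pi(y))$. A given edge lies on at most $Ca^{d+1}$ such parts, and $\max\pi\le Ca^{-d}$. The required bound follows.
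\end{proof}

The next estimate is rough, and only serves to adjust the size of the tree.

\begin{Lemma}\label{lem:rough}
For $\delta>0$, there is $C$ such that, for large $n$ and all admissible $k\le n$,
\[
\Prob\big(\#\cT=k,\ \max_v|S_v|\le\delta a\big)\ge n^{-C(1+k/a^4)} .
\]
\end{Lemma}

\begin{proof}
By (F3), there is an admissible $k_0\asymp a^4$ such that $\Prob_k(\max|S_v|\le\delta a-1)\ge1/2$ for all admissible $k\le3k_0$. With (F1), this settles the case $k\le3k_0$.

Otherwise, fix $j\ge2$ with $\mu_j>0$, and require that the root has $j$ children, all at a given neighbour of $0$. The first child carries a tree of size $k_0$ that stays within distance $\delta a-1$ of its root. The last $j-2$ children are leaves. This has probability at least $cn^{-3/2}$. The second child must carry a tree of the admissible size $k-k_0-j+1$. We repeat the construction from this child, alternating between $0$ and its neighbour, until the remaining size is at most $3k_0$.
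\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

We may assume that $\cO$ is defined by finitely many bounded Lipschitz test functions. Fix $\delta>0$, small in terms of $\cO$, $\varrho$ and $\varrho'-\varrho$. Let $\eta>0$ be small, and put $\eps=\eta a^{-2}$. Constants may depend on $g$ and $\delta$. They depend on $\eta$ only when written $C_\eta$.

\medskip\noindent\textbf{1) The change of measure.}
Set $m=(1-\eps)G/F$ on $D$, and $m=0$ elsewhere. Let $\mu^{(m)}$ be the exponential tilting of $\mu$ with mean $m$, with $\mu^{(0)}=\delta_0$. It exists by Lemma \ref{lem:G}(i), and its second moment is at most $Cm$. Its relative entropy with respect to $\mu$ is the Cram\'er transform $\psi^*(m)$. We have $\psi^*(m)\le C(m-1)^2$ in our range of values, and $\psi^*(m)\sim(m-1)^2/(2\sigma^2)$ as $m\to1$.

Consider the measure $\Prob^*$ of (F2), with $h$ chosen below. We translate the whole tree so that the root has law $\pi_0=\pi(\cdot\mid|x|\le\delta a)$. Note that $\pi_0\le C\pi$. Call \emph{trunk} the union of the spine and the bushes. We define a new law $\bQ$ for the trunk by making two changes:
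\begin{itemize}
\item the positions $X_0,\dots,X_h$ of the spine form a Markov chain with kernel $K$, started from $\pi_0$;
\item a vertex of a bush with position $x$ has offspring distribution $\mu^{(m(x))}$.
\end{itemize}
The mean matrix of the bushes is $M(x,y)=m(x)P(x,y)$, and $FM=(1-\eps)F$. Let $\cG=\sum_{k\ge0}M^k$, so that $F\cG=F/\eps$.

Let $\overline N_x$ be the mean number of bush vertices at $x$ under $\bQ$. Each $X_i$ has law at most $C\pi\le Ca^{-d}G$. The mean number of roots of bushes at $x$ is thus at most $Cha^{-d}F(x)$. Hence
\begin{equation}\label{eq:dom}
\overline N\le Ch\eps^{-1}a^{-d}F .
\end{equation}

\medskip\noindent\textbf{2) A law of large numbers.}
For $u:\Z^d\to[-1,1]$, let $Y_u$ be the sum of $u(S_v)$ over the bush vertices. Its conditional mean given $(X_i)$ is $\sigma^2\sum_{i<h}\Phi_u(X_i)$, where $\Phi_u=P\cG u$.

On $D$, define $\tilde u=Pu/F$ and $\mathcal U=\sum_{k\ge0}(1-\eps)^kK^k$. An induction gives $PM^ku=(1-\eps)^kF\,K^k\tilde u$ on $D$. Therefore
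\[
\Phi_u=F\,\mathcal U\tilde u\ \text{ on }D,\qquad\cG u=u+(1-\eps)G\,\mathcal U\tilde u .
\]
By Lemma \ref{lem:G}(i), $\|\tilde u\|_{L^2(\pi)}\le C$, so that $\|\mathcal U\tilde u\|_{L^2(\pi)}\le C/\eps$. Also, $\pi(\tilde u)=Z^{-1}\sum_xF(x)u(x)$. By Lemma \ref{lem:G}(iii), $\mathcal U$ has norm at most $Ca^2$ on centred functions. Hence
\begin{equation}\label{eq:mean}
\eps\,\pi(\Phi_u)=\frac{\pi(F)}Z\sum_xF(x)u(x)+O(\eta).
\end{equation}
In particular $\pi(\Phi_1)\asymp1/\eps$ when $\eta$ is small.

By \eqref{eq:scale}, we can choose $\gamma=\gamma_n$ with $s^{-1/2}\ll\gamma\ll1/\log n$. Let $h$ be the largest integer such that
\[
h\big(1+\sigma^2\pi(\Phi_1)\big)\le(1-\gamma)n .
\]
Then $h\asymp\eps n=\eta a^2s$, and \eqref{eq:dom} becomes $\overline N\le Cna^{-d}F$.

We now bound the fluctuations of $Y_u$. By Lemma \ref{lem:G}(iii) and the bound $\pi_0\le C\pi$,
\[
\E_\bQ\Big(\sum_{i<h}\Phi_u(X_i)-h\pi(\Phi_u)\Big)^2\le Cha^2\|\Phi_u\|_{L^2(\pi)}^2\le C_\eta na^4 .
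\]
Given $(X_i)$, reveal the bushes generation by generation. A new vertex at $y$ contributes $\cG u(y)$ to the conditional mean of $Y_u$. All the offspring numbers involved have second moment at most $C$ times their mean. By orthogonality of martingale increments, the expected conditional variance of $Y_u$ is at most
\[
C\sum_y\overline N_y\,(\cG u(y))^2\le Cn\big(1+\|\mathcal U\tilde u\|_{L^2(\pi)}^2\big)\le C_\eta na^4 .
\]
Altogether, uniformly in $u$,
\begin{equation}\label{eq:var}
\E_\bQ\big(Y_u-\sigma^2h\pi(\Phi_u)\big)^2\le C_\eta n^2/s .
\end{equation}

Let $\mathcal A$ be the event that the trunk has the following three properties:
\begin{itemize}
\item it lies within distance $\varrho a+1$ of the origin;
\item the number $k=n-h-Y_1$ belongs to $[\gamma n/2,2\gamma n]$;
\item $|Y_{f(\cdot/a)}/n-\int fg|\le C\eta$ for each test function $f$ defining $\cO$.
\end{itemize}
The first property holds $\bQ$-almost surely. By \eqref{eq:mean} and \eqref{eq:var}, $\bQ(\mathcal A)\to1$. The same estimates, being uniform in $u$, give
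\begin{equation}\label{eq:l1}
\sum_x\big|\overline N_x/n-a^{-d}F(x)\big|\le C\eta+o(1).
\end{equation}

\medskip\noindent\textbf{3) The entropy.}
The relative entropy of $\bQ$ with respect to the law of the trunk under $\Prob^*$ is
\[
\mathcal H=\E_\bQ\sum_{i<h}\log\frac{G(X_{i+1})}{F(X_i)}+\sum_x\overline N_x\,\psi^*(m(x)).
\]
The first sum equals $\log\frac{G(X_h)}{G(X_0)}+\sum_{i<h}\log\frac{G(X_i)}{F(X_i)}$. By Lemma \ref{lem:G}(i), it is at most $C+Cha^{-2}\le C+C\eta s$.

For the second sum, fix a small $\kappa>0$. Lemma \ref{lem:G}(ii) gives $F\psi^*(m)\le Ca^{-4}$. Since $\overline N\le Cna^{-d}F$, the sites with $\phi(x/a)\le\kappa$ contribute at most $(C\kappa+o(1))s$. On the other sites, uniformly,
\[
a^4\psi^*(m(x))=\frac1{2\sigma^2}\Big(\eta+\frac{\Delta g}{2dg}(x/a)\Big)^2+o(1),
\]
which is bounded by a constant depending on $\kappa$. Using \eqref{eq:l1}, and letting $\eta\to0$ and then $\kappa\to0$, we get
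\[
\limsup_{\eta\to0}\limsup_{n\to\infty}\frac{\mathcal H}s\le\frac1{8d^2\sigma^2}\int\frac{(\Delta g)^2}g=\beta\cE(g).
\]

\medskip\noindent\textbf{4) Conclusion.}
The entropy inequality gives
\[
\log\Prob^*(\mathcal A)\ge\log\bQ(\mathcal A)-\frac{\mathcal H+1}{\bQ(\mathcal A)} .
\]
On $\mathcal A$, the integer $k$ is large and congruent to $1$ modulo $\mathsf d$, hence admissible. Require that the tree carried by $v_h$ has exactly $k$ vertices and stays within distance $\delta a$ of $X_h$. By Lemma \ref{lem:rough}, this has conditional probability at least $n^{-C(1+\gamma s)}=e^{-o(s)}$.

The whole tree then has $n$ vertices, and all but $o(n)$ of them lie in bushes. Translate it by $-X_0$. If $\delta$ and $\eta$ are small, it now satisfies $L\in\cO$ and $\max|S_v|\le\varrho'a$. A tree of size $n$ has at most $n$ vertices at height $h$. So, by (F2), passing from $\Prob^*$ to $\Prob$ costs at most a factor $n$. Conditioning on $\#\cT=n$ can only increase the probability of this event. Letting $\eta\to0$ ends the proof. \qed

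\section{From the type counts to the range}\label{sec:range}

Fix a scale $a$ and an integer $\ell$. In this section, $L$ is projected on $\bT_\ell$. We let $R^\ell\le R$ be the number of sites of the discrete torus $\Z^d/\ell a\Z^d$ visited by the projected walk. The next result says that $R^\ell$ is governed by $L$, outside an event that is negligible at speed $s$.

\begin{Proposition}\label{prop:range}
Let $\eta,\Lambda>0$. For every small enough $t>0$, and then for all large $n$, the following holds with $\Prob_n$-probability at least $1-e^{-\Lambda s}$.
\begin{itemize}
\item[(i)] If $a^d=o(n)$, there is a set $E\subset\bT_\ell$ with $|E|=R^\ell/a^d$ and $\int_EH_tL\ge1-\eta$.
\item[(ii)] If $d\ge5$ and $a^d\sim n$, then $|R^\ell/n-\Psi(H_tL)|\le\eta$.
\end{itemize}
\end{Proposition}

\subsection{Cutting the tree into pieces}

Fix $\alpha\in(0,1)$ and an integer $q<n$. Consider the subtrees $\cT_v$ with at most $q$ vertices that are maximal for inclusion. Those with at least $\alpha q$ vertices are called \emph{pieces}. A vertex is \emph{stray} if it lies in no piece. Equivalently, it lies in no subtree $\cT_v$ whose size is in $[\alpha q,q]$.

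Let $\cF$ be the $\sigma$-field generated by the tree with positions outside the pieces, by the positions of the roots of the pieces, and by their sizes $k_1,k_2,\dots$ Conditionally on $\cF$, the pieces are independent, and the $i$-th one is a translate of a tree with law $\Prob_{k_i}$. Note that $\sum_ik_i^2\le qn$.

\begin{Lemma}\label{lem:stray}
For each $\eta>0$, there are $\alpha,c>0$ such that, whenever $q$ and $n/q$ are large enough,
\[
\Prob_n(\text{more than $\eta n$ vertices are stray})\le Cn^{3/2}e^{-cn/q}.
\]
\end{Lemma}

\begin{proof}
Use the coding of (F1), and let $q\le i\le n-q$. Let $j$ be the last time at which $W$ attains its minimum on $[i-\sqrt\alpha\,q,i]$. Then the $j$-th vertex is an ancestor of the $i$-th, and its subtree ends when $W$ next hits $W_j-1$. Call $i$ \emph{good} if $i-j\ge\alpha q$ and this hitting time is at most $i+q/2$. For $\alpha\le1/4$, a good index is not stray.

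Now take the $\xi_i$ i.i.d. By Donsker's theorem, for $\alpha$ small and $q$ large, each index is good with probability at least $1-\eta/4$. Indeed, the minimum is unlikely to be attained in the last fraction $\sqrt\alpha$ of the interval, and $W_i-W_j$ is of order $\alpha^{1/4}\sqrt q$.

Group the $\xi_i$ in blocks of length $q$. Changing one block changes the number of good indices by at most $3q$. By McDiarmid's inequality, more than $\eta n/2$ indices fail to be good with probability at most $2e^{-cn/q}$. The $2q$ indices left out are negligible, and conditioning costs a factor $Cn^{3/2}$.
\end{proof}

\subsection{The mean profile of a piece}

\begin{Lemma}\label{lem:profile}
There is a probability density $\rho$ on $\R^d$ such that, in $L^1(\R^d)$ as $k\to\infty$:
\begin{itemize}
\item[(i)] $y\mapsto k^{d/4-1}\,\E_k\big[N_{\lfloor k^{1/4}y\rfloor}\big]$ converges to $\rho$;
\item[(ii)] if $d\ge5$, $y\mapsto k^{d/4-1}\,\Prob_k\big(N_{\lfloor k^{1/4}y\rfloor}>0\big)$ converges to $c_*\rho$.
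\end{itemize}
\end{Lemma}

\begin{proof}
For a finite plane tree $\bt$, let $n_k(j,\bt)$ be the mean number, under $\Prob_k$, of vertices $v$ at height $j$ such that $\cT_v$ has shape $\bt$. Let $A_j$ be the number of bushes along a spine of length $j$, and put $k'=k-j-\#\bt$. By (F1) and (F2),
\[
n_k(j,\bt)=\frac{\Prob(\cT=\bt)}{\Prob(\#\cT=k)}\,\E\Big[\frac{A_j}{k'}\,\Prob(W_{k'}=-A_j\mid A_j)\Big],
\]
where $W$ is independent of $A_j$. We have $A_j/j\to\sigma^2$ in $L^1$, and $A_j\equiv k'$ modulo $\mathsf d$ whenever $\Prob(\cT=\bt)>0$.

Set $w_k(j)=\sigma^2je^{-\sigma^2j^2/(2k)}$. The local limit theorem gives $n_k(j,\bt)=\Prob(\cT=\bt)w_k(j)+o(\sqrt k)$, uniformly for $j/\sqrt k$ in compact subsets of $(0,\infty)$. Both $n_k(j,\bt)$ and $\Prob(\cT=\bt)w_k(j)$ have total sum asymptotic to $k$. Hence, by Scheff\'e's lemma,
\begin{equation}\label{eq:fringe}
\sum_{j,\bt}\big|n_k(j,\bt)-\Prob(\cT=\bt)w_k(j)\big|=o(k).
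\end{equation}
Thus $\E_k[N_x]$ equals $\sum_jw_k(j)P^j(0,x)$, up to an error $o(k)$ in $\ell^1$. The weights $w_k(j)$ vary slowly, so parity averages out. The local central limit theorem gives (i), with $\rho$ a mixture of Gaussian densities.

For (ii), fix $q$. Let $Z_x$ be the number of maximal subtrees with at most $q$ vertices that visit $x$, plus the number of vertices $v$ with $S_v=x$ and $\#\cT_v>q$. Then $Z_x\ge\mathbf 1_{\{N_x>0\}}$.

We can write $Z=\sum_v\tau_v$, with the following functions $\tau_v$. If $\#\cT_v>q$, then $\tau_v=\mathbf 1_{\{S_v\}}$. Otherwise, $\tau_v$ is the indicator of the range of $\cT_v$, minus the indicators of the ranges of the subtrees of the children of $v$. The function $\tau_v(S_v+\cdot)$ is bounded, has bounded support, and depends only on $\cT_v$ and its steps. By \eqref{eq:fringe}, the rescaled function $\E_k[Z]$ therefore converges in $L^1$ to $c_q\rho$, for some constant $c_q$.

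Given $\eta$, take $\alpha$ from Lemma \ref{lem:stray}. The sum $\sum_xZ_x$ is at most the number of stray vertices plus the sum of the ranges of the pieces. By (F5), it follows that $c_q\le c_*+2\eta$ for large $q$. On the other hand, $\sum_x\Prob_k(N_x>0)\sim c_*k$. Since $\E_k[Z_x]\ge\Prob_k(N_x>0)$, these two functions are at $\ell^1$ distance at most $(2\eta+o(1))k$, and $c_q\geq c_*$. Letting $\eta\to0$ proves (ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:range}}

It is enough to obtain errors of size $C\eta$. Take $\alpha$ from Lemma \ref{lem:stray}, and $q=\lfloor(\delta a)^4\rfloor$ with $\delta\in(0,1)$. We call an event \emph{negligible} if its probability is at most $Cn^{3/2}e^{-cn/q}$ for large $n$, where $c$ depends on $\eta$ but not on $\delta$ or $t$. As $n/q\ge s/\delta^4$, a fixed number of negligible events have total probability at most $e^{-\Lambda s}$ once $\delta$ is small. Outside a negligible event, at most $\eta n$ vertices are stray.

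Let $N^{(i)}$ be the type counts of the $i$-th piece on the discrete torus. Put $\overline N^{(i)}=\E_n[N^{(i)}\mid\cF]$, and define on $\bT_\ell$
\[
\overline f(y)=\frac{a^d}n\sum_i\overline N^{(i)}_{\lfloor ay\rfloor}.
\]

\medskip\noindent\textbf{1) Comparison of $\overline f$ with $H_tL$.}
Every $k_i$ lies in $[\alpha q,q]$, so Lemma \ref{lem:profile}(i) applies uniformly to the pieces. It gives
\[
\|\overline f-H_t\overline f\|_1\le\sup\big\{\|\rho-H_u\rho\|_1:u\le2t\delta^{-2}\alpha^{-1/2}\big\}+o(1).
\]
This is at most $\eta$ if $t$ is small.

Let $L'$ be the part of $L$ coming from the pieces. For fixed $t$, we have $\|H_t\overline f-\E_n[H_tL'\mid\cF]\|_1=o(1)$. Consider
\[
Y=\big\|H_tL'-\E_n[H_tL'\mid\cF]\big\|_1 .
\]
The heat kernel is bounded and the torus has finite volume. Conditional independence thus gives $\E_n[Y\mid\cF]=O(\sqrt{q/n})=o(1)$. Changing the $i$-th piece changes $Y$ by at most $2k_i/n$. By McDiarmid's inequality, $\{Y>\eta\}$ is negligible. Adding the stray vertices, we conclude that outside a negligible event,
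\begin{equation}\label{eq:compare}
\|\overline f-H_tL\|_1\le4\eta .
\end{equation}

\medskip\noindent\textbf{2) Proof of (i).}
Let $\mathsf r(k)$ be $k^{d/4}$ if $d\le3$, $k/\log k$ if $d=4$, and $k$ if $d\ge5$. On the discrete torus, the return probability of simple random walk at time $j\ge1$ is at most $C(j^{-d/2}+a^{-d})$. Write $k=k_i$, so that $k\le a^4$. We use (F4) for the pairs at distance $j\le\sqrt k$, and bound the number of other pairs by $k^2$. This gives
\begin{equation}\label{eq:second}
\E_n\Big[\sum_x\big(N_x^{(i)}\big)^2\,\Big|\,\cF\Big]\le Ck\sum_{1\le j\le\sqrt k}j^{1-d/2}+Ck^{2-d/4}\le\frac{Ck^2}{\mathsf r(k)} .
\end{equation}

Given $\cF$, reveal the pieces one at a time. Let $U_i$ be the set of sites not visited by the first $i-1$ pieces. Call the $i$-th piece \emph{useful} if $\overline N^{(i)}(U_i)\ge\eta k_i$. This is known before the piece is revealed.

For a useful piece, $N^{(i)}(U_i)\ge\eta k_i/2$ with conditional probability at least $\eta/2$, because $N^{(i)}(U_i)\le k_i$. By \eqref{eq:second}, Markov's inequality and Cauchy--Schwarz, the piece then visits at least $c\eta^3\mathsf r(k_i)$ sites of $U_i$ with conditional probability at least $\eta/4$. Call this a \emph{success}.

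The torus has $(\ell a)^d$ sites, so the number of successes is $O(a^d/\mathsf r(q))$. This is $o(n/q)$: for $d\le4$ by \eqref{eq:scale}, and for $d\ge5$ because $a^d=o(n)$. By comparison with a binomial variable, the event that more than $\eta n/q$ pieces are useful is therefore negligible.

Outside this event, useful pieces have total size at most $\eta n$. So $\sum_i\overline N^{(i)}$ gives mass at most $2\eta n$ to the unvisited sites. Let $E$ be the union of the cubes $a^{-1}(x+[0,1)^d)$ over the visited sites $x$. Then $\int_E\overline f\ge1-3\eta$, and \eqref{eq:compare} gives (i).

\medskip\noindent\textbf{3) Proof of (ii).}
Let $R'$ be the number of sites of the discrete torus visited by the pieces. It differs from $R^\ell$ by at most the number of stray vertices. Changing the $i$-th piece changes $R'$ by at most $k_i$. Hence, outside a negligible event,
\[
\big|R^\ell-\E_n[R'\mid\cF]\big|\le2\eta n .
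\]
Let $p_i(x)$ be the conditional probability that the $i$-th piece visits $x$. By independence,
\[
\Big|\E_n[R'\mid\cF]-\sum_x\big(1-e^{-\sum_ip_i(x)}\big)\Big|\le\sum_{i,x}p_i(x)^2 .
\]

By (F3), if $\delta$ is small, each piece has diameter less than $a$ in $\Z^d$ with probability at least $1-\eta$. Projection on the torus is then injective on its range. With Lemma \ref{lem:profile}, this gives
\[
\big\|p_i-c_*\overline N^{(i)}\big\|_1\le(\eta+o(1))k_i .
\]

Next, approximate $\rho$ in $L^1$ by a bounded function with compact support. By Lemma \ref{lem:profile}(i), $p_i\le\overline N^{(i)}\le u_i+u_i'$, where $u_i,u_i'\ge0$, $\|u_i\|_\infty=O(k_i^{1-d/4})=o(1)$ and $\|u_i'\|_1\le\eta k_i$. As $p_i\le1$ and $\|p_i\|_1\le k_i$, we get $\sum_xp_i(x)^2\le(\eta+o(1))k_i$.

Since $a^d\sim n$, these estimates show that $|\E_n[R'\mid\cF]/n-\Psi(\overline f)|\le C\eta$. Together with \eqref{eq:compare}, this proves (ii). \qed

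\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
The upper bound is Proposition \ref{prop:upper}. The lower bound follows from Proposition \ref{prop:lower} and Corollary \ref{cor:dense}.

For the last claim, the probability measures on $\overline{B_1}$ form a compact set, on which the minimum of $\cE$ is $\varrho_d^4$ by Proposition \ref{prop:FK}(i). This gives the upper bound. For the lower bound, approximate a minimizer on a slightly smaller ball by regular densities of radius less than $1$, and apply Proposition \ref{prop:lower} with $\varrho'=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Take $a=\lfloor r_n^{1/d}\rfloor$. This is a scale, with $a^d\sim r_n=o(n)$ and $s\sim nr_n^{-4/d}$.

\emph{Lower bound.} Let $\varrho<\omega_d^{-1/d}$. For large $n$, the ball of radius $\varrho a$ contains at most $r_n$ sites. The last claim of Theorem \ref{thm:ldp}, applied to the scale $\lfloor\varrho a\rfloor$, gives $\liminf s^{-1}\log\Prob_n(R\le r_n)\ge-\beta(\varrho_d/\varrho)^4$. This tends to $-\beta\lambda_d$ as $\varrho\uparrow\omega_d^{-1/d}$.

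\emph{Upper bound.} Let $I=-\limsup s^{-1}\log\Prob_n(R\le r_n)$, which is finite. Fix $\ell$, $\eta>0$ and $\Lambda>I$, and take $t$ small. By Proposition \ref{prop:range}(i), outside an event of probability $e^{-\Lambda s}$, the inequality $R\le r_n$ forces the projection of $L$ to lie in
\[
\mathcal C=\Big\{\nu:\sup_{|E|\le1+\eta}\int_EH_t\nu\ge1-\eta\Big\}.
\]
This set is closed, since $\nu\mapsto H_t\nu$ is continuous from the weak topology to $L^1(\bT_\ell)$. By Proposition \ref{prop:upper}, it contains a density $f_\eta$ with $\beta\cE(f_\eta)\le I$. If $t$ is small enough, \eqref{eq:heat} shows that $f_\eta$ gives mass at least $1-3\eta$ to a set of volume $1+\eta$.

Let $\eta\to0$. By Lemma \ref{lem:basic}, a subsequence of $(f_\eta)$ converges in $L^1$ to a probability density $f$ on $\bT_\ell$. It satisfies $\beta\cE(f)\le I$ and $|\{f>0\}|\le1$. Lemma \ref{lem:cut} turns $f$ into a function on $\R^d$ with mass at least $1-C\ell^{-1/2}$ and energy at most $I/\beta+O(\ell^{-1/2})$, which is positive on a set of volume at most $1$. By Proposition \ref{prop:FK}(ii),
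\[
(1-C\ell^{-1/2})\lambda_d\le I/\beta+O(\ell^{-1/2}).
\]
Letting $\ell\to\infty$ gives $I\ge\beta\lambda_d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:traps}]
Put $u_n=n^{d/(d+4)}$. By Theorem \ref{thm:small}, for every $x>0$,
\[
u_n^{-1}\log\Prob_n(R\le xu_n)\to-\beta\lambda_dx^{-4/d}.
\]
We have $\E_n[e^{-\nu R}]\ge e^{-\nu xu_n}\Prob_n(R\le xu_n)$. Conversely, for $\eps>0$ and $j_0\ge1$,
\[
\E_n[e^{-\nu R}]\le e^{-\nu j_0\eps u_n}+\sum_{j=1}^{j_0}e^{-\nu(j-1)\eps u_n}\,\Prob_n(R\le j\eps u_n).
\]
Hence $u_n^{-1}\log\E_n[e^{-\nu R}]$ tends to $-\min_{x>0}(\nu x+\beta\lambda_dx^{-4/d})$, which is the announced value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
By Lemma \ref{lem:J}, $0<J(b)<\infty$. Take $a=\lfloor n^{1/d}\rfloor$. This is a scale, with $s\sim n^{1-4/d}$.

\emph{Lower bound.} Let $\eps>0$. By continuity of $J$ and Corollary \ref{cor:dense}, there is a regular density $g$, of some radius $\varrho$, with $\Psi(g)<b$ and $\cE(g)\le J(b)+\eps$. Choose $\eta>0$ with $\Psi(g)<b-2\eta$, an integer $\ell>2(\varrho+1)$, and $\Lambda>\beta\cE(g)$.

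For small $t$, the measures whose projection $\nu$ on $\bT_\ell$ satisfies $\Psi(H_t\nu)<b-\eta$ form a neighbourhood $\cO$ of $g$. If $\max|S_v|\le(\varrho+1)a$, then $R=R^\ell$. Propositions \ref{prop:lower} and \ref{prop:range}(ii) thus give
\[
\Prob_n(R\le bn)\ge e^{-(\beta\cE(g)+o(1))s}-e^{-\Lambda s}.
\]
Letting $\eps\to0$ proves the lower bound.

\emph{Upper bound.} Let $I=-\limsup s^{-1}\log\Prob_n(R\le bn)$, which is finite. Fix $\ell$, $\eta>0$ and $\Lambda>I$. Apply Proposition \ref{prop:range}(ii), and then Proposition \ref{prop:upper} to the closed set $\{\nu:\Psi(H_t\nu)\le b+\eta\}$. For $t$ small, \eqref{eq:heat} yields a density $f_\eta$ on $\bT_\ell$ with $\beta\cE(f_\eta)\le I$ and $\Psi(f_\eta)\le b+2\eta$. By compactness, there is a probability density $f$ on $\bT_\ell$ with $\beta\cE(f)\le I$ and $\Psi(f)\le b$.

Truncate $f$ by Lemma \ref{lem:cut}. This does not increase $\Psi$, and it removes a mass $m\le C\ell^{-1/2}$. Restore this mass by adding a bump of mass $m$ and volume $m$. By \eqref{eq:bump},
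\[
J(b+C\ell^{-1/2})\le I/\beta+O(\ell^{-1/2})+Cm^{1-4/d}.
\]
Let $\ell\to\infty$. Since $J$ is continuous, $I\ge\beta J(b)$.
\end{proof}

\end{document}
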